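\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\newtheorem{pro}{Proposition}
\newtheorem{dfi}{Definition}
\newtheorem{ntn}{Notation}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{rem}{Remark}
\newtheorem{lem}{Lemma}
\newtheorem{exa}{Example}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\Pol{\mathcal{P}}
\def\mass{\mathbf{M}}

\newenvironment{pf}{\begin{trivlist}\item[]{\bf Proof\ }}
{\mbox{}\hfill\rule{.08in}{.08in}\end{trivlist}}

\title{Filling inequalities in nilpotent groups: rational exponents and loss on domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We show that for every rational $\alpha\geq 2$, some finitely generated nilpotent group has Dehn function $n^\alpha$. The examples have the form $\Z^N\rtimes\Z^2$. Their filling function with real coefficients is quadratic, so bounded closed forms do not detect $\alpha$. We also determine their $L^\infty$ Poincar\'e constant for 2-forms on pairs of concentric balls. It improves polynomially with the loss on the domain, and this is the origin of the fractional exponents.
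\end{abstract}

\tableofcontents

\section{Introduction}

Poincar\'e inequalities bound a primitive of a closed form in terms of the form. At large scale, they give rise to quasi-isometry invariants, among which $L^{q,p}$-cohomology. In \cite{Pcup}, this theory is pushed to the limiting exponents by means of inequalities with a loss on the domain: the form lives on a ball, its primitive on a smaller one. In degree 2 and for the exponent $\infty$, a Poincar\'e inequality is dual to an isoperimetric inequality, where loops are filled with real chains. Filling them with discs instead leads to the Dehn function.

For nilpotent groups, the known estimates on these invariants are expressed in terms of weights of differential forms and related integers, \cite{Gro}, \cite{BMS}, \cite{Pit}, \cite{All}, \cite{Young}, \cite{PR}, \cite{LPT}, \cite{GLP}. In class $c$, the Dehn function is $O(n^{c+1})$, \cite{GHR}, and it is an old problem to decide which growth rates occur. Wenger found nilpotent groups whose Dehn function is $O(n^2\log n)$ but not $O(n^2)$, \cite{Wenger}; their growth exponent is still $2$. Fractional exponents abound among finitely presented groups, \cite{Bfrac}, \cite{BB}, \cite{BBFS}, but we know of no earlier nilpotent group with a non-integer exponent. We shall prove
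\begin{itemize}
  \item that every rational number $\geq 2$ is the exact exponent of a nilpotent group,
  \item that this exponent can be invisible to real chains, hence to bounded forms.
\end{itemize}

The proof rests on two ideas.
\begin{enumerate}
  \item We identify two elements lying at different depths in the lower central series. Llosa Isenrich, Pallier and Tessera did this with central elements, \cite{LPT}. Ours are not central, and as a result some loops of length $n$ are best filled by travelling to distances much larger than $n$.
  \item We bound areas from below with a closed 2-form of polynomial growth. Its growth is offset by slicing the filling and using integrality of the slices.
\end{enumerate}

Here are the definitions and results. Write $f\asymp g$ if $f/g$ stays between two positive constants for large values of the variables.

\begin{dfi}
Let $G$ be a simply connected Lie group with a left-invariant Riemannian metric. Its \emph{Dehn function} $\delta(n)$ is the supremum, over Lipschitz loops of length $\leq n$, of the infimal area of a Lipschitz disc spanning the loop. Replacing discs with compactly supported integral (resp. normal) 2-currents, and area with mass, defines $\delta_{\Z}(n)$ (resp. $\delta_{\R}(n)$). Thus $\delta_\R\leq\delta_\Z\leq\delta$.
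\end{dfi}

If $\Gamma$ is a cocompact lattice in $G$, then $\delta$ is equivalent to the combinatorial Dehn function of $\Gamma$, \cite{Bword}, \cite{BT}. In particular, for $\alpha>1$, one of them is $\asymp n^\alpha$ if and only if the other one is.

\begin{dfi}
\label{groups}
Let $\Pol_a$ denote the space of real polynomials of degree $\leq a$ in two variables $X,Y$. The group $\R^2$ acts on it by translations, $\tau_uP=P(\cdot-u)$. Given integers $m\geq 1$ and $k\geq m+3$, set
\begin{eqnarray*}
E&=&\Pol_{k-1}\oplus\Pol_m,\\
M&=&\{(f,f')\,;\,f\in\R[X],\ \deg f\leq m\}\subset E,\\
G_{k,m}&=&(E/M)\rtimes\R^2.
\end{eqnarray*}
Let $\Gamma_{k,m}\subset G_{k,m}$ be the subgroup generated by $\Z^2$ and the pairs of polynomials with integer coefficients.
\end{dfi}

The subspace $M$ is translation invariant and rational. So $G_{k,m}$ is a nilpotent Lie group, and $\Gamma_{k,m}$ is a lattice of the form $\Z^N\rtimes\Z^2$, with $N=\binom{k+1}{2}+\binom{m+1}{2}$.

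\begin{thm}
\label{main}
The filling functions of $G_{k,m}$ satisfy
\begin{eqnarray*}
\delta(n)\asymp\delta_\Z(n)\asymp n^{\frac{2k}{m+2}},\qquad \delta_\R(n)\asymp n^2.
\end{eqnarray*}
Consequently, for every rational number $\alpha\geq 2$, there is a finitely generated, torsion free, metabelian, nilpotent group whose Dehn function is $\asymp n^\alpha$.
\end{thm}

Indeed, every rational $\alpha>2$ can be written $2k/(m+2)$ with $m\geq1$ and $k\geq m+3$, and $\Z^2$ takes care of $\alpha=2$.

\begin{exa}
$\Gamma_{4,1}=\Z^{11}\rtimes\Z^2$ has Dehn function $n^{8/3}$, and $\Gamma_{5,2}=\Z^{18}\rtimes\Z^2$ has Dehn function $n^{5/2}$.
\end{exa}

The linear phenomenon behind Theorem \ref{main} is the following. Let $B(r)$ denote the open ball of radius $r$ about the identity.

\begin{dfi}
For $n\leq R$, let $\mathrm{Poinc}(n,R)$ be the infimum of constants $K$ such that every smooth closed 2-form $\omega$ on $B(R)$ has a smooth primitive $\phi$ on $B(n)$ with
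$\|\phi\|_{L^\infty(B(n))}\leq K\,\|\omega\|_{L^\infty(B(R))}$.
\end{dfi}

\begin{thm}
\label{poinc}
There exists $\lambda>1$ such that in $G_{k,m}$, uniformly for $n\geq\lambda$ and $R\geq\lambda n$,
\begin{eqnarray*}
\mathrm{Poinc}(n,R)\asymp n+\frac{n^{k-1}}{R^m}.
\end{eqnarray*}
In the same range, the area needed to fill all loops of length $\leq n$ through the identity with discs contained in $B(R)$ is
\begin{eqnarray*}
\asymp n^{\frac{2k}{m+2}}+\frac{n^k}{R^m}.
\end{eqnarray*}
\end{thm}

So a bounded ratio of radii gives the integer exponent $k-m$ for areas. Real chains take full advantage of a larger domain, down to the Euclidean exponent 2. Discs stop doing so at $R=n^{k/(m+2)}$. In particular, in a nilpotent group, one cannot always achieve optimal area and linear diameter at the same time. For the dependence of filling functions on coefficients in other groups, see \cite{LM}.

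It was discovered in \cite{LPT} that the Dehn exponent of a nilpotent group can be smaller by one than that of its associated Carnot group. The gap can in fact be almost as large as the general bounds allow.

\begin{cor}
\label{cone}
$G_{k,m}$ has class $k-1$, and its associated Carnot group has Dehn function $\asymp n^k$. Thus, for $m=k-3$, the exponent of the group is $2+\frac{2}{k-1}$ and that of its Carnot group is $k$.
\end{cor}

Our method gives no information on irrational exponents, nor on non-integer exponents for Carnot groups.

\subsection{Plan of the paper}

Section \ref{input} shows that the extension $E\rtimes\R^2$ of $G_{k,m}$ has a quadratic Dehn function. In section \ref{holonomy}, the obstruction to lifting a loop to this extension is described as a polynomial in one variable. Section \ref{upper} removes the obstruction at the least cost, first with discs, then with real chains. The slicing argument, which shows that discs cannot do better, is in section \ref{lower}. Theorem \ref{poinc} and Corollary \ref{cone} are derived in section \ref{loss}.

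Throughout, $k$ and $m$ are fixed and $G=G_{k,m}$. Unless otherwise stated, $C$ denotes constants which depend only on $k$ and $m$. The choice of left-invariant metric affects only such constants, so we shall use a convenient one.

\section{Geometric input}
\label{input}

Jet groups in at least two variables have quadratic Dehn functions, \cite{Young}, \cite{WY}. We need a version where two jets of different orders sit over the same base point. We give a proof, which uses prolongation of functions as in these references, and Gromov's dyadic subdivision of loops, \cite{Gro}.

\subsection{Jets}

\begin{ntn}
Let $a_1=k-1$ and $a_2=m$. Let $J=E\rtimes\R^2$. Its points are written $(u,P)$, where $u=(x,y)\in\R^2$ and $P=(P_1,P_2)\in E$, and the product is
$$(u,P)(v,Q)=(u+v,P+\tau_uQ).$$
Give $E$ the inner product for which monomials are orthonormal, and $J$ the left-invariant metric $|du|^2+|\tau_{-u}dP|^2$.
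\end{ntn}

A tangent vector is \emph{horizontal} if, for $i=1,2$, the polynomial $\tau_{-u}dP_i$ is homogeneous of degree $a_i$. A Lipschitz map to $J$ is horizontal if its derivatives are, almost everywhere. The \emph{dilations}
\begin{eqnarray*}
h_t(u,P_1,P_2)=\big(tu,\ t^{a_1+1}P_1(\cdot/t),\ t^{a_2+1}P_2(\cdot/t)\big)
\end{eqnarray*}
are automorphisms. They preserve horizontality and multiply the length of horizontal vectors by $t$.

\begin{lem}
\label{drift}
Let $(u(t),P(t))$, $t\in[0,1]$, be a Lipschitz path of length $\ell$ in $J$. Let $z\in\R^2$ satisfy $|z-u(t)|\leq r$ for all $t$. Then, for $i=1,2$ and every multi-index $\beta$ with $|\beta|\leq a_i$,
\begin{eqnarray*}
|\partial^\beta(P_i(1)-P_i(0))(z)|\leq C\,\ell\,(1+r)^{a_i-|\beta|}.
\end{eqnarray*}
\end{lem}

\begin{pf}
Write $\dot P=\tau_u\xi$, so that $\int|\xi|\,dt\leq\ell$. The quantity to be estimated is $\int\partial^\beta\xi_i(t)(z-u(t))\,dt$, and $\partial^\beta\xi_i(t)$ has degree $\leq a_i-|\beta|$.
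\end{pf}

Given a smooth map $F=(F_1,F_2):\R^2\to\R^2$, let $T_uF\in E$ be the pair of Taylor polynomials of $F_1,F_2$ at $u$, of orders $a_1,a_2$. The \emph{prolongation} of $F$ is the map $jF(u)=(u,T_uF)$. If $P\in E$, then $jP(u)=(u,P)$.

\begin{lem}
\label{prolong}
$jF$ is horizontal, and its differential is bounded in terms of the derivatives of $F_i$ of order $a_i+1$. If the derivatives of $H_i$ of order $<a_i$ vanish at $u$, for $i=1,2$, then the path $s\mapsto j(F+sH)(u)$ is horizontal, with speed bounded in terms of the derivatives of $H_i$ of order $a_i$ at $u$.
\end{lem}

\begin{pf}
When $T_uF_i$ is differentiated with respect to $u$ in direction $v$, the sum telescopes to
$\sum_{|\beta|=a_i}\frac{1}{\beta!}\,\partial_v\partial^\beta F_i(u)\,(\cdot-u)^\beta$.
The velocity of the path is $T_uH$, and $\tau_{-u}T_uH_i$ is homogeneous of degree $a_i$.
\end{pf}

\subsection{Horizontal polygons}

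\begin{dfi}
A \emph{base edge} is a path $s\mapsto(u+sv,P)$, $s\in[0,1]$. A \emph{fibre edge} is a path $s\mapsto(u,P+sq)$, $s\in[0,1]$, where one component $q_i$ of $q$ is a real multiple of $L^{a_i}$, for a nonconstant affine function $L$ vanishing at $u$, and the other component is $0$. A \emph{polygon} is a finite concatenation of edges.
\end{dfi}

Polygons are horizontal. Left translations and dilations map polygons to polygons.

\begin{lem}
\label{join}
There exists $N_0$ such that any two points of $J$ at distance $\leq\ell$, where $\ell\geq1$, are joined by a polygon with at most $N_0$ edges and of length $\leq C\ell$.
\end{lem}

\begin{pf}
One may assume that the first point is the identity. By Lemma \ref{drift} with $z=0$, the dilation $h_{1/\ell}$ sends the second point into a fixed compact set. So it suffices to reach the points $(u,P)$ of this set with polygons of bounded length having boundedly many edges.

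The $a_i$-th powers of nonconstant affine functions span $\Pol_{a_i}$. Fix a basis of $E$ made of such powers, and a point on the zero line of each. Visit these points successively along base edges. At each of them, use a fibre edge to add the corresponding component of $P$. End with a base edge leading to $(u,P)$.
\end{pf}

Let $U\subset\R^2\times E$ be the open Euclidean unit ball. This proof also shows that in $J$, for $\ell\geq 1$,
\begin{equation}
\label{box}
B(\ell)\subset h_{C\ell}(U),\qquad h_\ell(U)\subset B(C\ell).
\end{equation}

\begin{lem}
\label{polygon}
A closed polygon with at most $3N_0$ edges and of length $\leq\ell$, where $\ell\geq1$, spans a Lipschitz disc of area $\leq C\ell^2$ which stays within distance $C\ell$ of it.
\end{lem}

\begin{pf}
After a translation and a dilation, the polygon passes through the identity and has length $\leq1$. It suffices to fill it with a horizontal disc of bounded area, contained in a fixed compact set.

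The vertices $(u,P)$ satisfy $|u|\leq1$ and $|P|\leq C$. Fix a smooth function $\psi$ on $\R^2$, equal to $1$ near $\{|u|\leq1\}$ and to $0$ near $\{|u|\geq2\}$. Let $w=(2,0)$. Join $(w,0)$ to each vertex $(u,P)$ by the image of the segment $[w,u]$ under $j(\psi P)$. Each edge, together with the paths leading to its ends, forms a triangle. We fill these triangles.

For a base edge from $(u,P)$ to $(u',P)$, use the image under $j(\psi P)$ of the planar triangle $wuu'$.

Consider a fibre edge from $(u,P)$ to $(u,P+q)$. Let $w'$ be a point where the zero line of $L$ meets the circle of radius $2$. By Lemma \ref{prolong}, the map
\begin{eqnarray*}
[u,w']\times[0,1]\to J,\qquad (v,s)\mapsto j(\psi P+s\psi q)(v),
\end{eqnarray*}
is horizontal. For $v=u$ it gives the edge, and for $v=w'$ it is constant. Let $D$ be the planar cone over the loop made of $[w,u]$, $[u,w']$ and an arc of the circle from $w'$ to $w$. The maps $j(\psi P)$ and $j(\psi P+\psi q)$ coincide along this arc. So the two images of $D$ and the above strip fit together into a disc which fills the triangle.

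All pieces are horizontal and have bounded Lipschitz constants, by Lemma \ref{prolong}.
\end{pf}

\subsection{Quadratic filling}

\begin{pro}
\label{quadratic}
In $J$, every loop of length $\leq\ell$, where $\ell\geq1$, spans a disc of area $\leq C\ell^2$ which stays within distance $C\ell$ of it.
\end{pro}

\begin{pf}
One may assume that $\ell=2^p$ and that the loop is a 1-Lipschitz map defined on $[0,2^p]$. For each dyadic interval of length $2^i$, $0\leq i\leq p$, join the images of its ends by a polygon provided by Lemma \ref{join}; for $i=p$, take the constant one. If $i\geq1$, the polygons attached to an interval and to its two halves form a closed polygon, which Lemma \ref{polygon} fills with area $\leq C4^i$. There remain $2^p$ loops of bounded length. Each of them, once translated to the identity and coned off in coordinates, spans a disc of bounded area and diameter. The total area is at most $C\sum_{i=0}^p2^{p-i}4^i\leq C4^p$.
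\end{pf}

\section{Holonomy of loops}
\label{holonomy}

\subsection{A polynomial valued 2-form}

We have $G=J/M$. Points of $G$ are written $(u,\bar P)$, with $\bar P\in E/M$. Let $\sigma:E/M\to E$ be the linear section whose image is the orthogonal complement of $M$. Give $G$ the left-invariant metric $|du|^2+|\sigma\tau_{-u}d\bar P|^2$. Then $J\to G$ is a Riemannian submersion, and $x$ is a 1-Lipschitz function on $G$.

Define an $E$-valued 1-form on $G$ by
\begin{eqnarray*}
A=\tau_u\,\sigma\,\tau_{-u}\,d\bar P.
\end{eqnarray*}
A path in $G$ lifts to a path in $J$ orthogonal to the fibres, and of the same length, by solving $dP=A$. Since $A\equiv d\bar P$ modulo $M$, the form $dA$ and the integrals of $A$ over cycles take their values in $M$. From now on, we identify $(f,f')\in M$ with the polynomial $f$.

\begin{dfi}
The \emph{holonomy} of a 1-cycle $c$ of $G$ is $f_c=\int_cA$. It is a polynomial in one variable, of degree $\leq m$.
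\end{dfi}

Holonomy is additive. A loop lifts to a closed loop of $J$ if and only if its holonomy vanishes. Left translation by $(v,\bar Q)$ pulls $A$ back to $\tau_vA$. So it changes holonomy by $\tau_v$, and the $M$-valued 2-form $\Omega=\tau_{-u}dA$ is left-invariant.

\begin{ntn}
For $t\in\R$, let $\Omega[t]$ (resp. $\Omega'[t]$) be the real 2-form obtained by evaluating the polynomial $\Omega$ (resp. its derivative) at $t$.
\end{ntn}

By left-invariance,
\begin{equation}
\label{growth}
|\Omega[t]|\leq C(1+|t|)^m,\qquad|\Omega'[t]|\leq C(1+|t|)^{m-1}.
\end{equation}
On $M$, $\tau_u$ is the translation by $x$. Therefore, for each fixed $t$, the form $\Omega[t-x]$ is closed, and for every compactly supported normal 2-current $T$, Stokes' formula reads
\begin{equation}
\label{stokes}
f_{\partial T}(t)=\int_T\Omega[t-x].
\end{equation}

\subsection{Size of holonomy}

The polynomial $f$ is read in $\Pol_{k-1}$, but its derivative can be read in $\Pol_m$. So derivatives of the holonomy obey much better estimates than its value.

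\begin{lem}
\label{size}
Let $c$ be an integral 1-cycle of mass $\leq\mu$, supported in $\{|x-s|\leq\mu\}$. Then
\begin{eqnarray*}
|f_c(s)|&\leq&C\mu(1+\mu)^{k-1},\\
|f_c^{(i)}(s)|&\leq&C\mu(1+\mu)^{m+1-i}\qquad\textrm{for }1\leq i\leq m.
\end{eqnarray*}
\end{lem}

\begin{pf}
An integral 1-cycle is a countable sum of Lipschitz loops, contained in its support, whose lengths add up to its mass, \cite[4.2.25]{Federer}. Let $\gamma$ be one of them, $\ell$ its length, and $y_0$ the $y$-coordinate of one of its points. Along a lift of $\gamma$, the coordinate $P$ increases by $(f_\gamma,f_\gamma')$. Apply Lemma \ref{drift} with $z=(s,y_0)$ and $r=2\mu$. The first component gives $|f_\gamma(s)|\leq C\ell(1+\mu)^{k-1}$. The second one, differentiated $i-1$ times in $X$, gives $|f_\gamma^{(i)}(s)|\leq C\ell(1+\mu)^{m+1-i}$. Sum over the loops.
\end{pf}

Integrality is essential here. It allows one to evaluate each loop at its own $y$-coordinate, to which it stays close.

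\subsection{Two families of loops}

\begin{lem}
\label{gamma}
For every $b\in\R$, there is a loop $\gamma_b$ based at the identity, of length $\leq C|b|^{1/k}$, whose holonomy is the constant polynomial $b$.
\end{lem}

\begin{pf}
Fix a polygon in $J$ from the identity to $(0,(1,0))$. For $b>0$, its image under $h_{b^{1/k}}$ ends at $(0,(b,0))$, and $(b,0)\in M$. So this image projects to a loop $\gamma_b$ of $G$. Elements of $M$ have no term of top degree in either component, hence horizontal paths are orthogonal to the fibres. Thus the dilated polygon is the lift of $\gamma_b$, and the holonomy is $b$. Let $\gamma_{-b}$ be the reversed loop, and $\gamma_0$ the constant loop.
\end{pf}

\begin{lem}
\label{square}
For every $b\in\R$, there is a loop $\kappa_b$ based at the identity, of length $\leq C|b|^{1/2}$, whose holonomy is $bX^m$, and which spans a disc of area $\leq C|b|$ and diameter $\leq C|b|^{1/2}$.
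\end{lem}

\begin{pf}
Let $Q=(X^mY,\,mX^{m-1}Y)\in E$ and $r=(X^m,\,mX^{m-1})\in M$. Then $\tau_{(0,y)}Q=Q-yr$, and $\tau_{(0,y)}$ fixes $M$ pointwise. So $\bar Q$ is fixed by $\tau_{(0,y)}$. On the plane
$$\{((0,y),t\bar Q)\,;\,(y,t)\in\R^2\}\subset G,$$
the induced metric is $dy^2+|\sigma\bar Q|^2dt^2$, and $A=(\sigma\bar Q-yr)\,dt$. Hence $dA=-r\,dy\wedge dt$ there. Take for $\kappa_b$ the boundary of the square $[0,|b|^{1/2}]^2$, suitably oriented.
\end{pf}

\section{Upper bounds}
\label{upper}

\subsection{Loops with small holonomy}

\begin{lem}
\label{small}
For every $C_1$, there exists $C_2$ with the following property. Let $R\geq1$. Let $\gamma$ be a loop based at the identity, of length $\leq C_1R$, such that
\begin{eqnarray*}
|f_\gamma^{(i)}(0)|\leq C_1R^{m+2-i}\qquad\textrm{for }0\leq i\leq m.
\end{eqnarray*}
Then $\gamma$ spans a disc of area $\leq C_2R^2$ contained in $B(C_2R)$.
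\end{lem}

\begin{pf}
In this proof, constants depend on $C_1$. The polynomial $R^{-m-2}f_\gamma(RX)$ has bounded coefficients. Expanding it in the basis $(X-l)^m$, $l=0,\ldots,m$, gives
\begin{eqnarray*}
f_\gamma=\sum_{l=0}^m b_l\,(X-lR)^m,\qquad|b_l|\leq CR^2.
\end{eqnarray*}
Let $\eta_l$ be the loop which follows the $x$-axis up to the point $((lR,0),0)$, runs through the left translate of $\kappa_{b_l}$ based there, and comes back along the axis. It has length $\leq CR$ and holonomy $b_l(X-lR)^m$. It spans a disc of area $\leq CR^2$ in $B(CR)$.

The loop $\gamma\,\eta_0^{-1}\cdots\eta_m^{-1}$ has zero holonomy. So it lifts to a closed loop of length $\leq CR$ in $J$. Fill the lift by Proposition \ref{quadratic}, project the disc to $G$, and attach the discs spanned by the $\eta_l$.
\end{pf}

Let $\gamma$ be any loop of length $\leq n$ based at the identity, $n\geq1$. Set $b=f_\gamma(0)$. By Lemma \ref{size}, $|b|\leq Cn^k$, and $\gamma\gamma_b^{-1}$ satisfies the assumptions of Lemma \ref{small} with $R=n$. Therefore
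\begin{equation}
\label{reduce}
\gamma\gamma_b^{-1}\textrm{ spans a disc of area }\leq Cn^2\textrm{ in }B(Cn).
\end{equation}
So only the loops $\gamma_b$ remain to be filled.

\subsection{Discs}

\begin{pro}
\label{discs}
Let $1\leq n\leq R$. Every loop of length $\leq n$ based at the identity spans a disc contained in $B(CR)$, of area at most
$C(R^2+n^k/R^m)$.
\end{pro}

\begin{pf}
By (\ref{reduce}), it suffices to treat $\gamma_b$ with $|b|\leq Cn^k$. Subdivide the interval between $0$ and $b$ into at most $1+Cn^k/R^{m+2}$ intervals of length $\leq R^{m+2}$. If $b'$ and $b''$ are the ends of one of them, the loop $\gamma_{b''}\gamma_{b'}^{-1}$ has length $\leq Cn$ and constant holonomy $b''-b'$. Lemma \ref{small} fills it in $B(CR)$ with area $\leq CR^2$. Together, these discs fill $\gamma_b$.
\end{pf}

The choice $R=n^{k/(m+2)}$ yields
\begin{equation}
\label{up}
\delta(n)\leq Cn^{\frac{2k}{m+2}}.
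\end{equation}

\subsection{Real chains}

With real coefficients, one can replace a loop with a small multiple of a longer one.

\begin{pro}
\label{real}
Let $1\leq n\leq R$. Every loop of length $\leq n$ based at the identity bounds a real linear combination of discs contained in $B(CR)$, of mass at most
$C(n^2+n^k/R^m)$.
\end{pro}

\begin{pf}
Again, it suffices to treat $\gamma_b$ with $|b|\leq Cn^k$. Let $n_i=2^{i/k}n$, and let $p$ be the largest integer such that $n_p\leq R$. The loop $\gamma_{2^{i+1}b}\,\gamma_{2^ib}^{-2}$ has length $\leq Cn_i$ and zero holonomy. By Lemma \ref{small}, it spans a disc $D_i$ of area $\leq Cn_i^2$ in $B(Cn_i)$. As currents,
\begin{eqnarray*}
\gamma_b=2^{-p}\gamma_{2^pb}-\sum_{i=0}^{p-1}2^{-i-1}\partial D_i.
\end{eqnarray*}
Since $k>2$, we have $\sum_i2^{-i}n_i^2\leq Cn^2$. The loop $\gamma_{2^pb}$ has length $\leq CR$. Proposition \ref{discs} fills it in $B(CR)$ with area $\leq CR^{k-m}$. Finally, $2^{-p}\leq2(n/R)^k$.
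\end{pf}

Letting $R$ tend to infinity shows that $\delta_\R(n)\leq Cn^2$. The reverse inequality is obtained by integrating the bounded closed form $dx\wedge dy$ over squares in the plane $\{\bar P=0\}$. So $\delta_\R(n)\asymp n^2$.

\section{Lower bound for integral fillings}
\label{lower}

\begin{pro}
\label{low}
For $n$ large, every compactly supported integral 2-current $T$ with boundary $\gamma_{n^k}$ satisfies
$\mass(T)\geq C^{-1}n^{\frac{2k}{m+2}}$.
\end{pro}

Together with (\ref{up}) and the last paragraph, this proves Theorem \ref{main}. The rest of this section is devoted to the proof of Proposition \ref{low}. We write $\gamma=\gamma_{n^k}$. Let $\ell=Cn\geq1$ be an upper bound for its length. Then $|x|\leq\ell$ on $\gamma$.

\subsection{Slices}

For $s\in\R$, let $T_s$ be the restriction of $T$ to $\{x>s\}$. According to \cite[4.2.1, 4.3.6]{Federer}, for almost every $s$, $T_s$ is an integral current, and
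\begin{eqnarray*}
\partial T_s=\gamma_{|\{x>s\}}+c_s,
\end{eqnarray*}
where $c_s$ is supported in $\{x=s\}$ and $\int\mass(c_s)\,ds\leq\mass(T)$. Set
\begin{eqnarray*}
\mu(s)=\mass(c_s)+2\ell\,\mathbf{1}_{[-\ell,\ell]}(s),\qquad\rho^2=\mass(T)+4\ell^2.
\end{eqnarray*}
Then $\rho\geq1$ and
\begin{equation}
\label{coarea}
\int_\R\mu(s)\,ds\leq\rho^2.
\end{equation}
For every $s$, define a polynomial $g_s$ by
\begin{eqnarray*}
g_s(t)=\int_{T_s}\Omega[t-x].
\end{eqnarray*}
By (\ref{stokes}), it is the holonomy of $\partial T_s$ for almost every $s$. Derivatives of $g_s$ are always taken with respect to $t$.

\begin{lem}
\label{slice}
For almost every $s$ and for $1\leq i\leq m$,
$$|g_s^{(i)}(s)|\leq C\mu(s)(1+\mu(s))^{m+1-i}.$$
\end{lem}

\begin{pf}
If $|s|\leq\ell$, the cycle $\partial T_s$ has mass $\leq\mu(s)$ and is supported in $\{|x-s|\leq2\ell\}$, so Lemma \ref{size} applies to it. If $s>\ell$, then $\partial T_s=c_s$, and Lemma \ref{size} applies again. If $s<-\ell$, then $\partial T_s=\gamma+c_s$. As $f_\gamma$ is constant, $g_s$ has the same derivatives as $f_{c_s}$, and one applies Lemma \ref{size} to $c_s$.
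\end{pf}

The next lemma recovers the holonomy of $\gamma$ from these derivatives alone.

\begin{lem}
\label{moment}
$\displaystyle n^k\leq C\rho^2+\int_\R|g_s'(s)|\,ds$.
\end{lem}

\begin{pf}
Choose $s_0$ such that $x>s_0$ on the support of $T$. On this support,
\begin{eqnarray*}
\Omega[s_0-x]=\Omega[0]-\int_{s_0}^{x}\Omega'[s-x]\,ds.
\end{eqnarray*}
Integrate over $T$. By (\ref{stokes}) and Fubini's theorem,
\begin{eqnarray*}
n^k=f_\gamma(s_0)=\int_T\Omega[0]-\int_{s_0}^{\infty}g_s'(s)\,ds.
\end{eqnarray*}
The form $\Omega[0]$ is bounded, so the first term is at most $C\,\mass(T)$.
\end{pf}

\subsection{The case $m=1$}

Here $\Omega'$ is a bounded form, so $|g_s'(s)|\leq C\,\mass(T)\leq C\rho^2$ for all $s$. Where $\mu(s)>\rho$, this is less than $C\rho\,\mu(s)$. Where $\mu(s)\leq\rho$, Lemma \ref{slice} gives the same bound. Lemma \ref{moment} and (\ref{coarea}) then imply that $n^k\leq C\rho^3$, i.e. $\rho^2\geq C^{-1}n^{2k/3}$.

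In words, the filling must carry a charge over a certain distance. The charge is at most the area, and carrying it requires slices whose length is at least its square root.

\subsection{The general case}

When $m>1$, the form $\Omega'[s-x]$ is unbounded. The uniform estimate on $g_s'(s)$ is obtained by moving to a nearby short slice.

\begin{lem}
\label{uniform}
For every $s$, $|g_s'(s)|\leq C\rho^{m+1}$.
\end{lem}

\begin{pf}
By (\ref{coarea}), there exists $r\in[s-\rho,s]$ such that $\mu(r)\leq\rho$ and Lemma \ref{slice} holds at $r$. Thus $|g_r^{(i)}(r)|\leq C\rho^{m+2-i}$ for $1\leq i\leq m$. Taylor's formula for the polynomial $g_r'$ gives
\begin{eqnarray*}
|g_r'(s)|\leq\sum_{i=1}^m|g_r^{(i)}(r)|\,\rho^{i-1}\leq C\rho^{m+1}.
\end{eqnarray*}
The difference $g_r'(s)-g_s'(s)$ is the integral of $\Omega'[s-x]$ over the part of $T$ where $r<x\leq s$. By (\ref{growth}), its absolute value is at most $C\rho^{m-1}\mass(T)\leq C\rho^{m+1}$.
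\end{pf}

Use Lemma \ref{uniform} where $\mu(s)>\rho$, and Lemma \ref{slice} where $\mu(s)\leq\rho$. In both cases,
\begin{eqnarray*}
|g_s'(s)|\leq C\rho^m\mu(s)
\end{eqnarray*}
almost everywhere. By Lemma \ref{moment} and (\ref{coarea}), $n^k\leq C\rho^{m+2}$. Therefore
\begin{eqnarray*}
\mass(T)=\rho^2-4\ell^2\geq C^{-1}n^{\frac{2k}{m+2}}-Cn^2.
\end{eqnarray*}
Since $k>m+2$, the last term is negligible for $n$ large. This proves Proposition \ref{low}, and Theorem \ref{main}.

\section{Loss on domains}
\label{loss}

In this section, $\omega_0=\Omega[-x]$. This is a closed 2-form on $G$. By (\ref{growth}) and (\ref{stokes}), for $R\geq1$,
\begin{equation}
\label{omega}
\|\omega_0\|_{L^\infty(B(R))}\leq CR^m,\qquad\int_T\omega_0=b\quad\textrm{whenever }\partial T=\gamma_b.
\end{equation}

\subsection{Confined fillings}

We prove the second assertion of Theorem \ref{poinc}. Choose $b=(n/C)^k$, so that $\gamma_b$ has length $\leq n$. By (\ref{omega}), a filling of $\gamma_b$ contained in $B(R)$ has area $\geq C^{-1}n^k/R^m$. By Proposition \ref{low}, its area is also $\geq C^{-1}n^{2k/(m+2)}$.

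Conversely, apply Proposition \ref{discs} with radius $R_0=\min(R/C,\,n^{k/(m+2)})$, which is $\geq n$ if $\lambda$ is large enough. The resulting disc lies in $B(R)$. Since $R_0^{m+2}\leq n^k$, its area is at most $Cn^k/R_0^m$, which is the announced bound.

\subsection{Poincar\'e inequalities}

We turn to the first assertion of Theorem \ref{poinc}, and begin with the lower bound. By Proposition \ref{discs}, for $b=(n/C)^k$ with $C$ large enough, $\gamma_b$ has length $\leq n$ and spans a disc in $B(n)$. So every primitive $\phi$ of $\omega_0$ on $B(n)$ has integral $b$ over $\gamma_b$, and $\|\phi\|_\infty\geq b/n$. With (\ref{omega}), this gives $\mathrm{Poinc}(n,R)\geq C^{-1}n^{k-1}/R^m$. The same argument, applied to $dx\wedge dy$ and a square, gives $\mathrm{Poinc}(n,R)\geq C^{-1}n$.

For the upper bound, let $\omega$ be a closed 2-form on $B(R)$ with $\|\omega\|_\infty\leq1$. Projecting (\ref{box}) to $G$ provides an open set $V$, convex in the coordinates $(u,\bar P)$, with $B(R/C)\subset V\subset B(R)$. Let $\phi_0$ be a smooth primitive of $\omega$ on $V$. We claim that, if $\lambda$ is large enough, every loop $\gamma$ in $B(n)$ satisfies
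\begin{equation}
\label{linear}
\Big|\int_\gamma\phi_0\Big|\leq K\,\mathrm{length}(\gamma),\qquad\textrm{where }K=C\Big(n+\frac{n^{k-1}}{R^m}\Big).
\end{equation}
Let $\ell$ be the length of $\gamma$.
\begin{itemize}
  \item If $\ell\leq1$, then $\gamma$ spans a nearby disc of area $\leq C\ell$.
  \item If $1\leq\ell\leq3n$, translate $\gamma$ to the identity and apply Proposition \ref{real} with a radius equal to a small fixed multiple of $R$. This yields a filling inside $V$, of mass $\leq C(\ell^2+\ell^k/R^m)\leq K\ell$.
  \item If $\ell>3n$, cut $\gamma$ into at most $2\ell/n$ arcs of length $\leq n$, and join their ends to the identity by minimizing geodesics. The previous cases apply to the resulting loops.
\end{itemize}
In each case, (\ref{linear}) follows from Stokes' formula.

For $z\in B(n)$, set
\begin{eqnarray*}
\theta(z)=\inf_c\Big(\int_c\phi_0+K\,\mathrm{length}(c)\Big),
\end{eqnarray*}
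where $c$ runs over paths in $B(n)$ from the identity to $z$. By (\ref{linear}), $\theta$ is finite. For every path $c$ in $B(n)$ from $z$ to $z'$, we have $\theta(z')-\theta(z)\leq\int_c\phi_0+K\,\mathrm{length}(c)$. So $\theta$ is locally Lipschitz, and $|\phi_0-d\theta|\leq K$ almost everywhere. Since $\phi_0$ is continuous, local mollification and a partition of unity produce a smooth function $\tilde\theta$ on $B(n)$ with $|\phi_0-d\tilde\theta|\leq2K$. The form $\phi=\phi_0-d\tilde\theta$ is the required primitive. This completes the proof of Theorem \ref{poinc}.

\subsection{The associated Carnot group}

We prove Corollary \ref{cone}. The group $J$ is a Carnot group, in which a monomial of degree $i$ has weight $k-i$ in $\Pol_{k-1}$ and weight $m+1-i$ in $\Pol_m$. The only element of weight $k$, up to scale, is $(1,0)$, which belongs to $M$. The element $(Y,0)$ has weight $k-1$ and does not belong to $M$. So $G$ has class $k-1$.

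The Carnot group associated with $G$ is $G_\infty=J/M_\infty$, where $M_\infty$ is spanned by the components of lowest weight of the elements of $M$. For $1\leq i\leq m$, the two components of $(X^i,iX^{i-1})$ have weights $k-i$ and $m+2-i$, and the second is smaller. Hence
\begin{eqnarray*}
M_\infty=\R(1,0)\oplus\{(0,g)\,;\,g\in\R[X],\ \deg g\leq m-1\}.
\end{eqnarray*}
Now both summands are translation invariant, and translations act trivially on the first one. Construct $A$ as in section \ref{holonomy}, with $M_\infty$ in place of $M$. The component of $dA$ along $(1,0)$ is a left-invariant closed 2-form on $G_\infty$, so it is bounded. The polygons of Lemma \ref{gamma} project to loops of length $\leq Cn$ in $G_\infty$, and this form has integral $n^k$ on each of their fillings. So the Dehn function of $G_\infty$ is at least $C^{-1}n^k$. It is at most $Cn^k$ by \cite{GHR}, since $G_\infty$ has a lattice and has class $k-1$.

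\begin{thebibliography}{99}

\bibitem{All} D. Allcock, \emph{An isoperimetric inequality for the Heisenberg groups}. Geom. Funct. Anal. {\bf 8} (1998), 219--233.

\bibitem{BMS} G. Baumslag, C. F. Miller III and H. Short, \emph{Isoperimetric inequalities and the homology of groups}. Invent. Math. {\bf 113} (1993), 531--560.

\bibitem{BB} N. Brady and M. Bridson, \emph{There is only one gap in the isoperimetric spectrum}. Geom. Funct. Anal. {\bf 10} (2000), 1053--1070.

\bibitem{BBFS} N. Brady, M. Bridson, M. Forester and K. Shankar, \emph{Snowflake groups, Perron-Frobenius eigenvalues and isoperimetric spectra}. Geom. Topol. {\bf 13} (2009), 141--187.

\bibitem{Bfrac} M. Bridson, \emph{Fractional isoperimetric inequalities and subgroup distortion}. J. Amer. Math. Soc. {\bf 12} (1999), 1103--1118.

\bibitem{Bword} M. Bridson, \emph{The geometry of the word problem}. In: Invitations to geometry and topology, Oxford Univ. Press (2002), 29--91.

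\bibitem{BT} J. Burillo and J. Taback, \emph{Equivalence of geometric and combinatorial Dehn functions}. New York J. Math. {\bf 8} (2002), 169--179.

\bibitem{Federer} H. Federer, \emph{Geometric measure theory}. Springer (1969).

\bibitem{GLP} J. Garc\'ia-Mej\'ia, C. Llosa Isenrich and G. Pallier, \emph{Dehn functions of central products of nilpotent groups}. Preprint (2023).

\bibitem{GHR} S. Gersten, D. Holt and T. Riley, \emph{Isoperimetric inequalities for nilpotent groups}. Geom. Funct. Anal. {\bf 13} (2003), 795--814.

\bibitem{Gro} M. Gromov, \emph{Asymptotic invariants of infinite groups}. London Math. Soc. Lecture Note Ser. {\bf 182}, Cambridge Univ. Press (1993).

\bibitem{LM} X. Li and F. Manin, \emph{Homological filling functions with coefficients}. Groups Geom. Dyn. {\bf 16} (2022).

\bibitem{LPT} C. Llosa Isenrich, G. Pallier and R. Tessera, \emph{Cone-equivalent nilpotent groups with different Dehn functions}. Proc. London Math. Soc. {\bf 126} (2023), 704--789.

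\bibitem{Pcup} P. Pansu, \emph{Cup-products in $L^{q,p}$-cohomology: discretization and quasi-isometry invariance}. arXiv:1702.04984.

\bibitem{PR} P. Pansu and M. Rumin, \emph{On the $\ell^{q,p}$ cohomology of Carnot groups}. Ann. H. Lebesgue {\bf 1} (2018), 267--295.

\bibitem{Pit} C. Pittet, \emph{Isoperimetric inequalities for homogeneous nilpotent groups}. In: Geometric group theory (Columbus, 1992), de Gruyter (1995), 159--164.

\bibitem{Wenger} S. Wenger, \emph{Nilpotent groups without exactly polynomial Dehn function}. J. Topol. {\bf 4} (2011), 141--160.

\bibitem{WY} S. Wenger and R. Young, \emph{Lipschitz extensions into jet space Carnot groups}. Math. Res. Lett. {\bf 17} (2010), 1137--1149.

\bibitem{Young} R. Young, \emph{Filling inequalities for nilpotent groups through approximations}. Groups Geom. Dyn. {\bf 7} (2013), 977--1011.

\end{thebibliography}

\end{document}
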